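# The vortex is the only solution of the Ginzburg–Landau system in the unit ball in dimensions N ≥ 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $N\ge4$ and every $\varepsilon>0$, we prove that the radial vortex is the only solution of the Ginzburg–Landau system in the unit ball of $\mathbb R^N$ with boundary value $x$. No minimality, stability or symmetry is assumed. For $N\ge 7$ the target may be any $\mathbb R^M$ with $M\ge N$. For $N=3$ we prove uniqueness for small $\varepsilon$.

## 1. Introduction

Let $B\subset\mathbb R^N$ be the unit ball and let $M\geq N$. The critical points $u:B\to\mathbb R^M$ of $\int_B\frac12|\nabla u|^2+\frac1{4\varepsilon^2}(1-|u|^2)^2$ with vortex boundary data solve
$$-\Delta u=\varepsilon^{-2}(1-|u|^2)u\ \text{ in }B,\qquad u(x)=x\ \text{ on }\partial B. \tag{1}$$
Finite-energy weak solutions satisfy $|u|\le1$ and are smooth on $\overline B$. One solution is the vortex $U=f(|x|)x/|x|$. Its profile is increasing, with $f(0)=0$ and $f(1)=1$.

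**Known results on minimizers.** Ignat, Nguyen, Slastikov and Zarnescu [9] proved that $U$ is the unique minimizer for $M\ge N\ge7$ and all $\varepsilon$, even for general convex potentials. For $M=N$ and the quartic potential, this was extended to $N=2$ by Chen, Liu, Wei and Yang [6], and to all $N\ge2$ by Ignat and Nguyen [8].

**Known results on arbitrary solutions.** Whether (1) has any other solution is a question going back to Bethuel, Brezis and Hélein [2, Problem 10] and, in general dimension, to Brezis [3]; see also [4, Open Problem 2.1]. For large $\varepsilon$, uniqueness follows from convexity. For $N=2$, Pacard and Rivière [12] proved it for small $\varepsilon$, and [1] gives a further partial result. I know of no earlier result covering all $\varepsilon$ in any dimension, or small $\varepsilon$ when $N\ge3$.

**Theorem 1.** *Let $u:B\to\mathbb R^M$ solve (1). Then $u=U$ in each of the following cases:*

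* *(a) $M=N\ge4$ and $\varepsilon>0$ is arbitrary;*
* *(b) $M\ge N\ge7$ and $\varepsilon>0$ is arbitrary;*
* *(c) $M=N=3$ and $\varepsilon<\varepsilon_0$, where $\varepsilon_0>0$ is an absolute constant.*

Thus, for the quartic potential and $N\ge4$, "unique minimizer" in [8, 9] becomes "unique critical point". Those theorems are not used in the proof.

The bound $N\ge7$ in (b) is sharp. For $N\le6$, $M>N$ and small $\varepsilon$, the vortex is unstable [7, Lemma 2.3], so a minimizer is a second solution. Remark 5 extends (b) to a class of convex potentials, though not to all those of [9]. We do not settle $N=2,3$ for intermediate $\varepsilon$.

**Method.** We divide $u$ by a radial profile and use a Pohozaev identity. This idea is due to Mironescu [11]; see also [10, 12, 13]. Hardy's inequality plays the role it has in [9], and the entire vortex serves as a comparison function, as it does in [6, 8]. There are three further ingredients:

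* a sharp lower bound for the mean normal derivative (Lemma 4);
* a centre for the Pohozaev identity at which a spherical mean of $u$ vanishes;
* a correction of the multiplier by a solution of the linearized radial equation.

## 2. The radial profile

Throughout, $N\ge3$ and
$$\kappa=\varepsilon^{-2},\qquad n=N-1,\qquad A=N-2.$$
Radial functions are regarded as functions of $t=\log r$, and **a prime denotes $\partial_t$**. So the argument $0$ means $r=1$. For a profile $g$, initially $g=f$, put
$$\sigma=g'/g,\quad y=1-g^2,\quad Y=y/g^2,\quad z=\kappa r^2y,\quad Z=\kappa r^2Y,$$
$$\chi=\kappa r^2g^2,\qquad \mu=r^Ag^2,\qquad m=\mu'/\mu=A+2\sigma .$$
The radial equation $g''+Ag'-ng+zg=0$ gives
$$\sigma'=(1-\sigma)(n+\sigma)-z,\qquad G:=\sigma'+A\sigma=n-\sigma^2-z. \tag{2}$$
Also $Y'=-2\sigma/g^2$ and $z'=2z-2\chi\sigma$. As $r\to0$, $f/r$ has a positive limit and $\sigma\to1$. Let $s=\sigma(0)>0$ be the boundary slope of $f$, and set
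$$\gamma_0=2/27,\qquad \bar z=n+\gamma_0,\qquad b=9/8 .$$

**Lemma 2.** *For $g=f$:*

* *(i) $y\le\sigma\le1$ and $z\le(n+3)(1-\sigma)$. Moreover $Z$ is nonincreasing and $Z\le n+3$.*
* *(ii) $\sigma\ge N/(N+\kappa r^2)$ where $\kappa r^2\le2N$.*
* *(iii) If $N\ge4$, then $G\ge-\gamma_0$, and hence $z\le\bar z$.*

*Proof.* (i) The equation $(1-\sigma)'+(n+\sigma)(1-\sigma)=z\geq 0$ gives $\sigma\le1$. Hence $(1-\sigma)'+N(1-\sigma)\ge z$. Since $z/r^2$ decreases, integration gives $1-\sigma\ge z/(n+3)$.

Put $J=\sigma-y$ and $Q=Z-n-3y$. Then $Q'=-2ZJ/y+6\sigma f^2$, and $J'=-f^2Q$ at the zeros of $J$. Also
$$J=\kappa r^2\Big(\frac1{Z(-\infty)}-\frac1{n+3}\Big)+o(r^2)\quad\text{as }r\to0. \tag{3}$$
Suppose $J<0$ on a maximal interval $(t_-,t_+)$. Since $J(0)>0$, we have $t_+<0$ and $Q(t_+)\le0$. As $Q$ increases strictly on the interval, $Q(t_-)<0$. If $t_-$ is finite, this gives $J'(t_-)>0$, which is impossible. If $t_-=-\infty$, it contradicts (3). So $J\ge0$. Then $Z'=-2ZJ/y\le0$, and (3) gives $Z(-\infty)\le n+3$.

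(ii) By (i), $\sigma'\ge(1-\sigma)(n+\sigma)-\kappa r^2\sigma$. The right side decreases in $\sigma$. The function $N/(N+\kappa r^2)$ satisfies the reverse inequality as long as it is at least $1/3$. Both functions tend to $1$ at $-\infty$, so comparison applies.

(iii) $G$ is positive at $-\infty$ and at $0$. At a negative minimum write $\sigma'=-j\sigma$ with $j=A+i$, so that $G=-i\sigma$ and $i>0$. The conditions $G'=0$ and $G''\ge0$ become
$$\chi\sigma=n(1-\sigma^2)+i\sigma(1-\sigma),\qquad j(j+N)\sigma^2\le\chi\sigma\,(2+2\sigma-j).$$
The second gives $i<2\sigma$, and then the first gives $\chi\sigma\le n$. Since $j(j+N)\ge2An$, we obtain $i\le2-A+2\sigma-2A\sigma^2$. This is impossible for $A\ge3$. For $A=2$ it gives $i\sigma\le2\sigma^2(1-2\sigma)\le2/27$. ∎

We shall use the following maximum principle.

**(MP)** *If $v$ is bounded below on $(-\infty,0]$, $v(0)\ge0$, and $(\mu v')'\le0$ wherever $v<0$, then $v\ge0$.*

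Indeed, otherwise $v<0$ and $v'>0$ at some point. To the left of that point $\mu v'$ stays above a positive constant, so $v\to-\infty$.

For $g=f$ let $\mathcal Mv=-v''-mv'+2\chi v$. Direct differentiation gives
$$\mathcal M\sigma=2z,\qquad \mathcal MY=2z+2G/f^2,\qquad \mathcal My=2f^2(n+3\sigma^2). \tag{4}$$
Let $H$ be the solution of $\mathcal MH=0$ that is regular at the origin and has $H(0)=1$. It satisfies $\mu H'=2\int_{-\infty}^t\mu\chi H$, and it is positive and increasing. Define
$$\varphi=\sigma-sH,\qquad \nu=-\varphi'(0)/A .$$
Then $\mathcal M\varphi=2z$ and $\varphi(0)=0$.

**Lemma 3.** *We have $s\to0$ as $\kappa\to\infty$. If $N=3$, then $0\le\varphi\le\frac52y$ and $0\le\nu\le5s$. If $N\ge4$, then*
$$0\le\varphi\le bY,\qquad 0\le A\nu\le\min\{2bs,\ s+2b(n+3)/\kappa\}.$$

*Proof.* Since $\sigma'\le n$, we have $Y\ge s^2/n$ at $t=-s/n$. Together with $Z\le n+3$, this gives $s^2=O(1/\kappa)$.

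(MP) gives $\varphi\ge0$. If $N=3$, then $z\le5f^2$, so $\mathcal M(\frac52y)\ge2z$. If $N\ge4$, then wherever $G<0$ we have $z>n-1$, and so
$$zf^2\ge z^2/(n+3)\ge2/3=9\gamma_0 .$$
Hence $\mathcal M(bY)\ge2z$ everywhere. Now (MP) gives the upper bounds for $\varphi$. Differentiating at $0$ gives $0\leq\nu\le5s$ and $0\le A\nu\le2bs$, respectively.

Green's formula for the pairs $(\varphi,H)$ and $(Y,H)$ gives
$$A\nu=\int_{-\infty}^0 2zH\mu,\qquad 2s=A\nu+2\int_{-\infty}^0 H\,(r^A\sigma)' .$$
Thus $A\nu=2\int_{-\infty}^0 r^A\sigma H'$. For $A\ge2$ we have $r^A\sigma\le sH+b(n+3)/\kappa$, and the last bound follows. ∎

Now keep $\kappa$ fixed and let the radius of the ball tend to infinity. Along a subsequence the profiles converge locally smoothly to the entire profile $F\le1$, which is positive because $Z\le n+3$. By scaling, **Lemma 2 also holds for $g=F$**. Since $\sigma\le s+bY$ and $s\to0$, we also get
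$$\sigma\le bY\qquad\text{for }g=F,\ N\ge4. \tag{5}$$

## 3. The mean normal derivative

In polar coordinates $x=q+r\omega$ about any point $q$, equation (1) reads
$$u''+Au'+\Delta_Su+\kappa r^2(1-|u|^2)u=0 . \tag{6}$$
We write $\langle\cdot\rangle$ for the mean over $\omega\in\mathbb S^{N-1}$. On $\partial B$, write the outward normal derivative of $u$ as $\alpha x+\beta$, with $\beta\perp x$.

**Lemma 4.** *Every solution of (1) satisfies $\operatorname{avg}_{\partial B}\alpha\ge s$.*

*Proof.* Take $q=0$. Put $\bar u=\langle u\rangle$, $v=u-\bar u$, $\Sigma=\langle|v|^2\rangle^{1/2}$, $\xi=\bar u\cdot v$ and $d=|v|^2-\Sigma^2$. Since $\xi$ and $d$ have mean zero,
$$\langle|u|^2u\cdot v\rangle=\Sigma^4+|\bar u|^2\Sigma^2+\langle(2\xi+d)(\xi+d)\rangle\ge\Sigma^4+|\bar u|^2\Sigma^2-\tfrac14\langle\xi^2\rangle\ge\Sigma^4 .$$
Multiply (6) by $v$ and average. Use $\langle|\nabla_Sv|^2\rangle\ge n\Sigma^2$ and $\Sigma'^2\le\langle|v'|^2\rangle$. Where $\Sigma>0$, this gives
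$$\Sigma''+A\Sigma'-n\Sigma+\kappa r^2(1-\Sigma^2)\Sigma\ge0 .$$
The quotient $Q=\Sigma/f$ is bounded, because $\Sigma=O(r)$. It satisfies $Q(0)=1$ and $(\mu Q')'\ge\mu\chi Q(Q^2-1)$ where $Q>0$. By (MP) applied to $1-Q$, we get $\Sigma\le f$. Hence $\operatorname{avg}_{\partial B}\alpha=\Sigma'(0)\ge s$. ∎

## 4. A divergence identity, and dimensions N ≥ 7

Fix $q\in B$ and $g\in\{f,F\}$. The quotient $w=u/g$, with $g$ evaluated at $r=|x-q|$, solves
$$w''+mw'+\Delta_Sw+nw+\chi(1-|w|^2)w=0 .$$
Let $\rho(t)$ be a weight. Let $c\in\{0,s\}$, where $c=s$ is allowed only for $g=f$, and put $\gamma=cH\mu$. Define
$$P=\frac\rho2\Big[|w'|^2-|\nabla_Sw|^2+n|w|^2-\frac\chi2(1-|w|^2)^2\Big]+\gamma\,w\cdot w'+\frac c2\mu H'(1-|w|^2),$$
$$T=(\rho w'+\gamma w)\cdot\nabla_Sw .$$
Multiply the equation by $\rho w'+\gamma w$ and use $(\mu H')'=2\mu\chi H$. This gives
$$P'+\operatorname{div}_ST=-\frac{a_1}2|w'|^2-\frac{a_2}2\big(|\nabla_Sw|^2-n|w|^2\big)-\frac{a_3}4\chi(1-|w|^2)^2, \tag{7}$$
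where
$$a_1=2m\rho-\rho'-2\gamma,\qquad a_2=\rho'-2\gamma,\qquad a_3=\rho'+2(1+\sigma)\rho-4\gamma .$$
Write $\bar w=\langle w\rangle$. If all $a_i\ge0$, the Poincaré inequality gives, on spheres contained in $\overline B$,
$$2\langle P\rangle'\le-a_1|\bar w'|^2+na_2|\bar w|^2 . \tag{8}$$

We shall conclude by the following observation.

**(R)** *If $q=0$, $g=f$, $c=0$, $\rho(0)=1$ and $\langle P(0)\rangle\le0$, then $u=U$.*

Indeed, the boundary condition gives $P(0)=\frac12|w'|^2$, so $u-U$ has zero Cauchy data on $\partial B$. Its extension $v$ by zero satisfies $|\Delta v|\le C|v|$, and so vanishes by unique continuation.

**Proof of Theorem 1(b).** Take $q=0$, $g=f$, $c=0$ and $\rho=r^A$. Then $a_1\ge Ar^A$, $a_2=Ar^A$ and $a_3>0$. As $r\to0$, the functions $w,w',\nabla_Sw$ are $O(1/r)$, so $P\to0$. Since $\bar w(0)=0$, inequality (8) and Hardy's inequality give
$$2\langle P(0)\rangle\le-A\int_{-\infty}^0e^{At}\big(|\bar w'|^2-n|\bar w|^2\big)\,dt\le-A\Big(\frac{A^2}4-n\Big)\int_{-\infty}^0e^{At}|\bar w|^2\,dt .$$
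For $N\ge7$ we have $A^2/4>n$, and (R) applies. ∎

**Remark 5.** Consider $-\Delta u=\kappa \dot W(1-|u|^2)u$, where $W\in C^2$ is convex, $W(0)=0$, $W>0$ elsewhere, and $\dot W$ is its derivative. Assume also that $\widetilde W(y)=(N-2)W(y)-2(1-y)\dot W(y)$ is convex on $[0,1]$. Then (b) holds for solutions with $|u|\le1$.

To see this, put $D_W=W(1-|u|^2)-W(y)-\dot W(y)(1-|u|^2-y)$. In $P$, replace $\frac14\chi(1-|w|^2)^2$ by $\kappa r^2D_W/(2f^2)$. We still have $0<\sigma\le1$. For $\rho=r^A$ the last term of (7) becomes
$$-\kappa r^N\big[N(1-\sigma)D_W+\sigma D_{\widetilde W}\big]/(2f^2)\le0 ,$$
and the rest of the proof is unchanged.

### Two choices of weight

In terms of $u$, the pair $(P,T)$ has the form
$$\begin{aligned}P&=\frac\Lambda2\Big[|u'|^2-|\nabla_Su|^2-\frac{\kappa r^2}2(1-|u|^2)^2\Big]-E\,u\cdot u'-\frac{\mathcal B}2(1-|u|^2)+K,\\ T&=(\Lambda u'-Eu)\cdot\nabla_Su .\end{aligned} \tag{9}$$
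Here $\Lambda=\rho/g^2$, $E=\sigma\Lambda-\gamma/g^2$, and $\mathcal B,K$ are functions of $t$. We use two choices.

**Choice I:** $c=0$ and $\rho=1$. Then
$$\Lambda=g^{-2},\qquad E=\sigma g^{-2},\qquad K=(\sigma^2+n-zy/2)/(2g^2).$$

**Choice II:** $g=f$, $c=s$, $\rho'=2\gamma$ and $\rho(0)=1$, for $t\le0$. Here $\gamma=(\sigma-\varphi)r^Af^2\le\sigma f^2$, so $\rho\ge f^2$. Therefore
$$\Lambda\ge1,\qquad \Lambda'=-2E,\qquad E=\sigma(\Lambda-r^A)+r^A\varphi\ge0 . \tag{10}$$

In both choices $\rho$ is nondecreasing, and
$$a_1\ge2A\rho,\qquad a_2=0,\qquad a_3\ge0. \tag{11}$$
For Choice II we also have
$$K'\le-A\sigma^2,\quad K(0)=\tfrac12(n-s^2),\quad E(0)=0,\quad \mathcal B(0)=n-s^2-sH'(0)=A(s-\nu). \tag{12}$$
The inequality follows by applying (7) to a constant unit vector $u$, for which $P=K$ and $T=0$. The values at $0$ are read off from the definition of $P$, using $sH'=\sigma'-\varphi'$ and (2).

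## 5. The centre and the core

In Sections 5–8 we assume $M=N\in\{4,5,6\}$. We use the following constants.

| $N$ | $\kappa_N$ | $p_N$ | $k_N:=A(n/N)^2$ | $e_N:=(n+3)\bar z/(4\kappa_N)$ |
|---|---|---|---|---|
| 4 | 25 | 0.18 | 1.125 | < 0.185 |
| 5 | 44 | 0.13 | 1.92 | < 0.163 |
| 6 | 70 | 0.10 | 25/9 | < 0.145 |

For $\kappa>\kappa_N$ put $\lambda=\sqrt{\kappa_N/\kappa}\in(0,1)$. Then
$$s\le0.44\lambda+0.16\lambda^2\le0.6\lambda,\qquad \nu\le\tfrac s2+0.27\lambda^2\le0.22\lambda+0.35\lambda^2\le0.57\lambda . \tag{13}$$
To prove this, apply Choice I to $u=U$, with $q=0$ and $g=F$. Then $P$ is nonincreasing and $P(-\infty)=0$. So $(s-\sigma_F)^2\le\kappa y_F^2/2$ at $r=1$. By Lemma 2(iii) and (5),
$$s\le\frac{\bar z}{\sqrt{2\kappa}}+\frac{b\bar z}{\kappa-\bar z}.$$
This gives the bound for $s$, and Lemma 3 gives the bound for $\nu$.

**Lemma 6.** *Suppose $B_{r_1}(q)\subset B$, $\kappa r_1^2\le\kappa_N$, and $u$ has mean zero on $\partial B_{r_1}(q)$. Put $t_1=\log r_1$. Then $\langle P(t_1)\rangle\le0$ for Choice I. If $\kappa>\kappa_N$, the same holds for Choice II.*

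*Proof.* Define $r_*=e^{t_*}$ by $\kappa r_*^2=\min\{2N,\kappa r_1^2\}$. For $t\le t_*$ put
$$\xi=\frac{\kappa r^2}{2N}\le1,\quad \psi=1+\xi,\quad m_0=A+\frac2{1+2\xi},\quad D=\psi+\frac n\psi,\quad k=2m_0-D .$$
By Lemma 2(ii), $m\ge m_0$. Also $2\sqrt3\le D\le N$, $k>1$, and
$$\psi(D-m_0)=\xi\Big(\xi+2-A+\frac2{1+2\xi}\Big)\ge-\frac\xi2 . \tag{14}$$
Change $\rho$ on $t<t_*$ so that it stays continuous and $\rho'=k\rho$. This does not change $P(t_1)$. Now $\rho=O(r^N)$, so $P\to0$ and $\rho|\bar w|^2\to0$ at $-\infty$.

Let $\eta=2\gamma/\rho$. We claim that $\eta\le\frac12$ for $t\le t_*$. In Choice I, $\eta=0$. In Choice II, $\eta(t_*)\le2sr_*^A\le2(0.6)(0.32)$, and (14) gives $\eta'/\eta\ge m-k\ge-\xi/2$. Hence $\eta\le0.384\,e^{1/4}<\frac12$.

It follows that, for $t<t_*$,
$$a_1\ge\rho(D-\eta)>0,\qquad a_2=\rho(k-\eta)>0,\qquad a_3>0 .$$
Let $\vartheta=n+\psi^2=\psi D$. By (14) and $A\ge2$,
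$$\vartheta'+k\psi^2-\psi^2D=2\psi\xi\Big(A-\xi-\frac2{1+2\xi}\Big)\ge\frac43\xi^2(3-2\xi).$$
On the other hand,
$$\frac{\vartheta^2}{D-\eta}-\psi^2D-n\eta=\eta\Big(\frac{\psi^2D}{D-\eta}-n\Big)\le\eta\,(1.17\psi^2-3).$$
The last expression is nonpositive for $\xi\le0.6$. For $0.6\le\xi\le1$ it is at most $0.84$, whereas $\frac43\xi^2(3-2\xi)\ge0.864$. Therefore $(\rho\vartheta)'-na_2\ge(\rho\vartheta)^2/a_1$. Completing the square,
$$-a_1|\bar w'|^2+na_2|\bar w|^2\le(\rho\vartheta|\bar w|^2)' .$$
By (8), $2\langle P(t_*)\rangle\le(\rho\vartheta|\bar w|^2)(t_*)$.

If $t_*=t_1$ we are done, because $\bar w(t_1)=0$. Otherwise $\vartheta(t_*)=n+4$. Then (8), (11) and Cauchy–Schwarz on $[t_*,t_1]$ give
$$2\langle P(t_1)\rangle\le\Big(n+4-\frac{2A}{t_1-t_*}\Big)\rho(t_*)|\bar w(t_*)|^2 .$$
Finally, $t_1-t_*\le\frac12\log\frac{\kappa_N}{2N}$. For $N=4,5,6$ this is less than $0.570$, $0.741$, $0.882$, while $\frac{2A}{n+4}=\frac47,\frac34,\frac89$. ∎

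If $\kappa\le\kappa_N$, Lemma 6 with $q=0$ and $r_1=1$, followed by (R), gives $u=U$.

Assume from now on that $\kappa>\kappa_N$. For $q\in\overline B$ put $r_1=\min\{\lambda,1-|q|\}$. The mean of $u$ over $\partial B_{r_1}(q)$ depends continuously on $q$, and it equals $q$ on $\partial B$. By Brouwer's theorem it vanishes at some $q\in B$. **Fix this $q$ and put $p=|q|$.**

If $p=0$, use Choice I with $g=f$. Lemma 6 and (8) give $\langle P(0)\rangle\le\langle P(t_1)\rangle\le0$, so $u=U$ by (R). It remains to exclude $p>0$.

## 6. The boundary flux

Parametrize $\partial B$ by $x=q+r(\omega)\omega$. From now on $\langle\cdot\rangle$ also denotes the $\omega$-mean of functions on $\partial B$. Put
$$x_1=\frac{x\cdot q}p,\quad \omega_1=\frac{\omega\cdot q}p,\quad h=(x-q)\cdot x,\quad q_T=q-(q\cdot x)x,\quad \theta=\frac{|q_T|^2}{h^2} .$$
With $S=(1-p^2+p^2\omega_1^2)^{1/2}$ and $t_0=\frac12\log(1-p^2)$, elementary geometry gives
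$$r=S-p\omega_1,\qquad h=rS=\frac{r^2+1-p^2}2,\qquad x_1=\frac{1+p^2-r^2}{2p},$$
$$\theta=\frac{r^2}{h^2}-1=\frac{p^2(1-\omega_1^2)}{S^2},\qquad \sinh(t-t_0)=-\frac{p\omega_1}{\sqrt{1-p^2}} .$$
Solid angle and surface measure are related by $d\omega=r^{-N}h\,d\mathcal H^{N-1}$.

Pairing $\omega$ with $-\omega$ and using $\langle\omega_1^2\rangle=1/N$, we obtain
$$\langle x_1\rangle=\frac{np}N,\quad \langle h^{-1}\rangle=\frac1{1-p^2},\quad \langle h\theta\rangle=\frac{np^2}N,\quad \langle\theta\rangle\le\frac{np^2}{N(1-p^2)}, \tag{15}$$
$$\langle t\rangle=t_0,\qquad \langle t^2\rangle\le t_0^2+\frac{p^2}{N(1-p^2)} . \tag{16}$$
In the same way $\langle r^2\rangle=1-Ap^2/N$. Since $\omega_1^2\le S^2$, also $\langle r^2\theta\rangle\le np^2(1+p^2)/N$. Hence
$$I_0:=\tfrac12\big[n-r^2(n+\theta)\big]\quad\text{satisfies}\quad\langle I_0\rangle\ge\frac{np^2}{2N}(A-1-p^2). \tag{17}$$
The formula for $\sinh(t-t_0)$ gives $|\nabla_St|^2=\theta$ and $\Delta_St=(n+\theta)(1-r^2/h)$. So every smooth function $\Psi(t)$ satisfies
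$$\big\langle\theta\Psi'+(n+\theta)(1-r^2/h)\Psi\big\rangle=0 . \tag{18}$$

For a pair of the form (9), the vector field $r^{-n}(P\omega+T)$ has divergence $r^{-N}(P'+\operatorname{div}_ST)$. On $\partial B$ we have $u'=h(\alpha x+\beta)-q_T$ and $|\nabla u|^2=\alpha^2+|\beta|^2+n$. So the flux of this field through $\partial B$, divided by $|\mathbb S^{N-1}|$, is
$$\Phi=\Big\langle\Lambda r^2\Big[\frac{\alpha^2+|\beta|^2-n}2-\frac{q_T\cdot\beta}h\Big]-\frac{Er^2\alpha}h+K\Big\rangle . \tag{19}$$
By Lemma 4, $c\langle r^N\alpha/h\rangle-c^2\ge0$. Subtract this quantity, and minimize pointwise over $\alpha$ and $\beta$. We get
$$\Phi\ge\langle I\rangle,\qquad I:=K+c^2-\frac{\Lambda r^2}2(n+\theta)-\frac{(1+\theta)j^2}{2\Lambda},\qquad j:=E+cr^A . \tag{20}$$

There is also an upper bound for $\Phi$. Suppose that $P'+\operatorname{div}_ST\le-a_0A|w'|^2$ on $B\setminus B_{r_1}(q)$, for a constant $a_0>0$. The mean of $w\cdot q/p$ is $0$ on the inner sphere and $\langle x_1/g\rangle$ on $\partial B$. The divergence theorem, Lemma 6 and Cauchy–Schwarz in $(t,\omega)$ therefore give
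$$\Phi\le-\frac{a_0A\langle x_1/g\rangle^2}L,\qquad L:=t_0-t_1\le\max\{\log(1/\lambda),\ \operatorname{artanh}p\}. \tag{21}$$
We shall show that (20) and (21) are incompatible. Note that
$$\lambda^2\log(1/\lambda)\le1/(2e)<0.184. \tag{22}$$

## 7. Exclusion of $p\ge p_N$

Use Choice I with $g=F$, for which $a_0=1$. Both $x_1$ and $1/F\geq 1$ are decreasing functions of $r$. Chebyshev's integral inequality gives $\langle x_1/F\rangle\ge np/N$. So
$$\Phi\le-k_Np^2/L . \tag{23}$$

Put $\zeta=z/(2n)$ and $\Psi=Y(1-\zeta)$. Then
$$2I=2I_0+n\Psi-Yr^2(n+\theta)-\theta\sigma^2/F^2 .$$
Subtracting (18) gives
$$2\langle I\rangle=2\langle I_0\rangle+\Big\langle\frac{\theta\,\mathcal D}{F^2}\Big\rangle-\frac1\kappa\Big\langle(n+\theta)Z\Big(1-\frac{1-\zeta}h\Big)\Big\rangle, \tag{24}$$
where
$$\mathcal D=-F^2(\Psi'+\Psi)-\sigma^2=2\sigma-y-\sigma^2+\zeta(3y-4\sigma+2\sigma y).$$

*We claim that $\mathcal D\ge0$.* By Lemma 2 and (5),
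$$\frac\sigma{b+\sigma}\le y\le\sigma,\qquad 0\le\zeta\le\min\{0.52,\ 1-\sigma\}.$$
For fixed $\sigma$ and $\zeta$, the expression $\mathcal D$ is affine in $y$, so it suffices to check the endpoints. At $y=\sigma$ it equals $\sigma[(1-\zeta)(1-\sigma)+\zeta\sigma]\ge0$. At $y=\sigma/(b+\sigma)$,
$$\frac{b+\sigma}\sigma\,\mathcal D=\frac54+\frac78\sigma-\sigma^2-\zeta\Big(\frac32+2\sigma\Big).$$
For $\sigma\le\frac12$ this is at least $0.47-0.165\sigma-\sigma^2>0$. For $\sigma\ge\frac12$ it is at least $\sigma^2+\frac38\sigma-\frac14>0$. The claim follows.

Next, $1-\zeta\ge c_0:=1-\bar z/(2n)\in[0.48,0.5]$. As functions of $r$, $Z$ decreases and $h$ increases. So there is a constant $Z_*\in[0,n+3]$ with $(Z-Z_*)(1-c_0/h)\le0$ on $\partial B$. By (15) and the inequality $1-c_0/h\le h/(4c_0)$,
$$\big\langle(n+\theta)(1-c_0/h)\big\rangle\le n\Big[1-\frac{c_0}{1-p^2}+\frac{p^2}{4c_0N}\Big].$$
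The right side is always at most $n(1-c_0)=\bar z/2$, and it is negative for $p\ge0.8$. Since $\langle I_0\rangle\ge0$, formula (24) yields
$$\Phi\ge-e_N\lambda^2\ \text{ for all }p,\qquad \Phi\ge0\ \text{ for }p\ge0.8 .$$

Comparing with (23), we get $p<0.8$ and $k_Np^2\le e_N\lambda^2L$. By (22) and $\operatorname{artanh}p\le p/(1-p^2)$, it follows that
$$k_Np^2\le0.184\,e_N\qquad\text{or}\qquad k_N\,p(1-p^2)\le e_N .$$
By the table, both inequalities fail on $[p_N,0.8]$. For the second, concavity reduces the check to the two endpoints. Hence $p<p_N$.

## 8. Exclusion of $0<p<p_N$

We now use Choice II.

### Extension to $r>1$

For $0\le t\le\log(1+p)$, define $(P,T)$ by (9) with
$$E=-(s+\nu)(r^A-1),\qquad \Lambda'=-2E,\qquad \mathcal B=A(s-\nu),\qquad K'=-A^2s^2/a .$$
Here $\Lambda$ and $K$ are taken continuous at $0$, and
$$a:=A\Lambda+2E=A\big(1-2(s+\nu)t\big)\ge0.61A$$
by (13). By (12), $P$ and $T$ are continuous across $r=1$.

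Write $y_u=1-|u|^2\in[0,1]$. Equation (6) gives
$$P'+\operatorname{div}_ST=-a|u'|^2+(\mathcal B-E'+AE)\,u\cdot u'+K'-\kappa r^2\Big[\frac{\Lambda+E}2y_u^2-Ey_u\Big].$$
We have $\mathcal B-E'+AE=2As$. The last bracket is nonnegative, because $E\le0$ and $\Lambda\ge1$. Extend $g=f$ continuously by $g'/g=As/a<1$, and keep $w=u/g$. Since $|u|\le1$,
$$P'+\operatorname{div}_ST\le-ag^2|w'|^2 .$$
Lemma 3 gives $\nu\le9s/8$, so
$$ag^2=A(a/A)^{\nu/(s+\nu)}\ge0.61^{9/17}A>0.76A .$$
For $r_1\le r\le1$ we have $\kappa r^2\ge\kappa_N(1-p_N)^2$, and hence
$$a_1/2\ge Af^2\ge A\big(1-\bar z/(\kappa r^2)\big)>0.8A .$$
Thus (21) holds with $a_0=0.76$.

The product $x_1(1/g-1)$ is nonnegative unless $1<r^2<1+p^2$. In that range $0<x_1\le p/2$ and $1-1/g\le t\le p^2/2$. So
$$\langle x_1/g\rangle\ge np/N-p^3/4\ge0.989\,np/N .$$
By (22) and $\operatorname{artanh}0.18<0.184$, we have $\lambda^2L\le0.184$. Since $n/N\ge3/4$, inequality (21) gives
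$$\Phi\le-2.98\,\lambda^2\,\frac{nAp^2}N . \tag{25}$$

### The lower bound

**Lemma 7.** *On $\partial B$,*
$$I\ge I_0+As(\nu-s)t-nAC_1t^2-\tfrac12C_2\theta, \tag{26}$$
*where $C_1=0.05+0.85\lambda+1.13\lambda^2$ and $C_2=0.02+0.26\lambda+1.06\lambda^2$.*

*Proof.* Put $\tau=A|t|$ and $X=\frac A2(\Lambda-1)$, so that $0\le\Lambda-1\le X$. By (12) and (20),
$$I=I_0-\frac nAr^2X+R-\frac\theta2\Big[(\Lambda-1)r^2+\frac{j^2}\Lambda\Big],\qquad R:=K-K(0)+\frac12\Big(s^2-\frac{j^2}\Lambda\Big). \tag{27}$$
Note that $nAt^2=\frac nA\tau^2$ and $A/n\le0.8$. We use (13) throughout. We also use
$$e^\tau-1-\tau\le0.59\tau^2,\qquad 2\big(e^\tau-1-\tau-\tfrac12\tau^2\big)\le0.17\tau^2\qquad(0\le\tau\le0.43).$$

**Case $r\le1$.** Here $\tau\le0.43$ and $\delta:=|t|\le0.2$. Since $(r^A\sigma)'=r^AG\ge-\gamma_0r^A$,
$$\sigma\le se^\tau+\frac{\gamma_0}A(e^\tau-1)\le0.02+0.93\lambda .$$
Let $\ell=A\int_t^0(\sigma-s)$. The bound just obtained and $\sigma'\le n$ give
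$$-\frac n{2A}\tau^2\le\ell\le(0.59s+0.03)\tau^2 . \tag{28}$$
For $t\le\tilde t\le0$ we also have $e^{A(t-\tilde t)}\sigma(t)\le\sigma(\tilde t)+\gamma_0(\tilde t-t)$. Integrating in $\tilde t$,
$$\sigma(1-r^A)\le s\tau+\ell+0.02\tau^2 .$$

Next, Lemma 3 gives $(\mu\varphi')'=2\mu(\chi\varphi-z)\le\bar z/4$. So $-\mu\varphi'\le A\nu+\bar z|t|/4$. Using $f\ge r$ and $A\ge2$,
$$r^A\varphi\le\int_0^\delta\Big(A\nu+\frac{\bar zv}4\Big)e^{4v-2\delta}\,dv\le\frac{A\nu}2\sinh2\delta+\frac{\bar z}8e^{2\delta}\delta^2\le\nu\tau+0.19\tau^2 .$$
The last step uses $\frac12\sinh2\delta\le\delta+0.135\delta^2$ and $\bar z/A^2\le0.77$. Therefore
$$0\le E_0:=\sigma(1-r^A)+r^A\varphi\le(s+\nu)\tau+\ell+0.21\tau^2 . \tag{29}$$

By (10), $dX/d\tau=E=E_0+\sigma(\Lambda-1)\le E_0+X$. Gronwall's inequality gives
$$X\le\big[0.59(s+\nu)+0.17(0.59s+0.24)\big]\tau^2\le X_1\tau^2,$$
where $X_1=0.041+0.44\lambda+0.32\lambda^2\le0.81$.

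Write $j=j_0+\sigma(\Lambda-1)$, with $j_0=E_0+se^{-\tau}$. By Cauchy–Schwarz, $j^2/\Lambda\le j_0^2+\sigma^2X$. By (28) and (29),
$$-s\tau\le j_0-s\le\nu\tau+\ell+(s/2+0.21)\tau^2,\qquad |j_0-s|\le(0.11+0.86\lambda)\tau .$$
By (12), $K-K(0)\ge A\int_t^0\sigma^2\ge s^2\tau+2s\ell$. Hence
$$\begin{aligned}R&\ge s^2\tau+2s\ell-s(j_0-s)-\tfrac12(j_0-s)^2-\tfrac12\sigma^2X\\ &\ge s(s-\nu)\tau+s\ell-\Big[s\big(\tfrac s2+0.21\big)+\tfrac12(0.11+0.86\lambda)^2+0.405\,\sigma^2\Big]\tau^2\\ &\ge As(\nu-s)t-\frac{ns}{2A}\tau^2-(0.007+0.236\lambda+0.91\lambda^2)\tau^2 .\end{aligned}$$
Now (26) follows from (27), because
$$X_1+\tfrac s2+0.8\,(0.007+0.236\lambda+0.91\lambda^2)\le C_1,$$
$$(\Lambda-1)r^2+j^2/\Lambda\le2X+j_0^2\le0.37X_1+(0.05+0.97\lambda)^2\le C_2 .$$

**Case $r\ge1$.** Here $\tau\le0.39$ and $r^2\le1.4$. The definitions give
$$X=(s+\nu)(e^\tau-1-\tau),\qquad j=s-\nu(e^\tau-1),\qquad A/a\le1+(s+\nu)\tau/0.61 .$$
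Consequently
$$r^2X\le(0.55\lambda+0.43\lambda^2)\tau^2,\qquad K-K(0)\ge-s^2\tau-0.35\lambda^2\tau^2,$$
$$\tfrac12(s^2-j^2)\ge s\nu\tau-0.25\lambda^2\tau^2,\qquad j^2\le0.36\lambda^2 .$$
Since $\Lambda\ge1$, inequality (26) holds with the smaller constants $0.55\lambda+0.91\lambda^2$ and $0.15\lambda+0.36\lambda^2$ in place of $C_1$ and $C_2$. ∎

We now average (26). In units of $nAp^2/N$, formulas (15)–(17) give the following lower bounds.

* The term $I_0$ contributes at least $0.24$.
* The linear term contributes at least $-0.03\lambda^2$. Indeed $s(\nu-s)\le s(0.27\lambda^2-s/2)\le0.037\lambda^4$, and $-0.52p^2\le t_0\le0$.
* The quadratic term contributes at least $-1.07C_1$.
* The $\theta$ term contributes at least $-0.26C_2$.

Using $0.98\lambda\le0.18+1.34\lambda^2$, we conclude that
$$\Phi\ge\big(0.18-0.98\lambda-1.52\lambda^2\big)\frac{nAp^2}N\ge-2.86\,\lambda^2\,\frac{nAp^2}N .$$
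This contradicts (25). Hence $p=0$ and $u=U$. Together with (b), this proves Theorem 1(a). ∎

## 9. Dimension three

Let $M=N=3$. Suppose that there are solutions $u\ne U$ along a sequence $\kappa\to\infty$. By Brouwer's theorem each has a zero $q\in B$. Put $p=|q|$.

**Step 1: $q\to0$.** Let $V=\frac\kappa4(1-|u|^2)^2$. Pohozaev's identity gives
$$\int_B\Big(\frac12|\nabla u|^2+3V\Big)=\frac12\int_{\partial B}(2-\alpha^2-|\beta|^2)\le4\pi=\frac12\int_B\Big|\nabla\frac x{|x|}\Big|^2 .$$
By Brezis, Coron and Lieb [5], $x/|x|$ is the unique minimizer of the Dirichlet energy among $\mathbb S^2$-valued maps with boundary value $x$. Hence $u\to x/|x|$ strongly in $H^1$, and $\int_BV\to0$.

Let $\mathcal E(\varrho)$ be the energy of $u$ in $B\cap B_\varrho(q)$, and apply Pohozaev's identity about $q$ on this set. Since $|q_T|^2\le2h\le4$, the integrand on $\partial B$ satisfies
$$\tfrac h2(\alpha^2+|\beta|^2-2)-q_T\cdot\beta\ge-3 .$$
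Therefore $\frac d{d\varrho}(\mathcal E/\varrho)\ge-C$.

The standard bound $|\nabla u|\le C/\varepsilon$ and $u(q)=0$ give $\mathcal E(\varepsilon)\ge c_1\varepsilon$ for some $c_1>0$. So $\mathcal E(\varrho)\ge c_1\varrho-C\varrho^2$ for $\varrho\ge\varepsilon$. But the energy of $x/|x|$ in a ball of radius $\varrho$ about a nonzero point is $O(\varrho^3)$. Hence $q\to0$.

**Step 2: $p>0$ and $\Phi\le0$.** Take $g=f$. Since $u(q)=0$, as $r\to0$ the quotient $w$ tends in $C^1(\mathbb S^2)$ to a linear function of $\omega$, and $w'\to0$. So $\langle P\rangle\to0$ in both Choices I and II.

If $p=0$, Choice I and (R) give $u=U$. Thus $p>0$. Use Choice II with the extension of Section 8. It is defined for large $\kappa$, since $\iota:=s+p\to0$ and $\nu\le5s$. Its divergence is nonpositive, so $\Phi\le0$.

**Step 3: $\Phi>0$.** For $N=3$, Lemmas 2(i) and 3 give $|G|\le4$ and $(\mu\varphi')'\le C$. So (28) and (29) hold in the form
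$$|\ell|\le C\tau^2,\qquad 0\le E_0\le(s+\nu)\tau+\ell+C\tau^2 .$$
The rest of the proof of Lemma 7 gives $\Lambda-1=O(\iota\tau^2)$ and $j-s=O(\iota\tau)$. It also gives (26) with $C_1,C_2=O(\iota)$. By (15)–(17), $\langle I\rangle\ge-o(p^2)$.

To gain a positive term, we use the Pohozaev identity for translations:
$$\operatorname{avg}_{\partial B}\Big[\tfrac12(q\cdot x)(\alpha^2+|\beta|^2)+q_T\cdot\beta\Big]=0 .$$
Write (19) as an average with respect to surface measure, and add this identity before minimizing in $\alpha$ and $\beta$. Put $\zeta=\Lambda/r=1+O(p)$. The coefficient of $\frac12(\alpha^2+|\beta|^2)$ changes from $\zeta h$ to $d:=\zeta h+q\cdot x=1+O(p)$.

* The minimum in $\beta$ changes from $-\zeta|q_T|^2/(2h)$ to $-(1-\zeta)^2|q_T|^2/(2d)=O(p^4)$. On average this gains $p^2/3+O(p^3)$.
* The minimum in $\alpha$ changes by $(j/r)^2(q\cdot x)/(2d\zeta h)=\frac12s^2\,q\cdot x+o(p^2)$. Its average is $o(p^2)$.

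Thus $\Phi\ge p^2/3-o(p^2)>0$ for large $\kappa$. This contradicts Step 2 and proves Theorem 1(c). ∎
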